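\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tot}{sum}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prot}[thm]{Protocol}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Linear-Size Provers in Two Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the satisfiability of any Boolean circuit with $n$ gates has an interactive oracle proof with two rounds and a constant number of queries, in which the prover is a Boolean circuit of size $O(n)$.
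\end{abstract}

\section{Introduction}

Let $\Phi(\sx,\sw)$ be a Boolean circuit of fan-in two, with a public input $\sx$ and a witness $\sw$. Its size $n$ is its number of gates, inputs included. A prover who knows $\sw$ wishes to convince a verifier that $\Phi(\sx,\cdot)$ is satisfiable.

\begin{dfn}
In an $r$-round public-coin IOP (interactive oracle proof) for $\Phi$, the prover sends $r$ binary strings, and between consecutive strings the verifier sends uniformly random bits. The verifier then tosses further coins, queries some bits of the strings, and accepts or rejects. The IOP has soundness error $\epsilon$ if:
\begin{itemize}
\item When $\Phi(\sx,\sw)=1$, the honest prover holding $\sw$ is accepted with probability $1$.
\item When $\Phi(\sx,\cdot)$ is unsatisfiable, every prover is accepted with probability at most $\epsilon$.
\end{itemize}
The prover has \emph{linear size} if its strings are computed from $\sx$, $\sw$ and the preceding messages of the verifier by Boolean circuits of total size $O(n)$.
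\end{dfn}

Thus a linear-size prover proves a statement at the cost of evaluating it, up to a constant factor. In particular its strings have total length $O(n)$.

An IOP with one round is a PCP. The shortest known constant-query PCPs, due to Gay and Jeronimo \cite{GJ}, have length $O(n\log n)$, and it is open whether length $O(n)$ is possible. IOPs were introduced in \cite{BCS,RRR}. Soon afterwards, Ben-Sasson, Chiesa, Gabizon, Riabzev and Spooner \cite{BCGRS} obtained length $O(n)$ and $O(1)$ queries in three rounds, with a polynomial-time prover. Ron-Zewi and Rothblum \cite{RR} obtained a linear-size prover for all Boolean circuits, with constant soundness error, in $O(\log n)$ rounds. Athamnah, Ron-Zewi and Rothblum \cite{ARR} reduced this to $\log^*n+O(1)$ rounds and $O(\log^*n)$ queries for a large class of circuits. It has remained open whether a linear-size prover is possible with a bounded number of rounds and few queries.

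We settle this question.

\begin{thm}\label{thm:intro}
Every Boolean circuit has a two-round IOP with a linear-size prover, $O(1)$ queries and soundness error $1/2$.
\end{thm}

See Theorem \ref{thm:main} for the full statement. The theorem improves the number of rounds in \cite{BCGRS} even if the cost of the prover is ignored. One round fewer would give a constant-query PCP of linear length. Our verifier has linear size, whereas that of \cite{ARR} runs in polylogarithmic time on the circuits treated there.

Here is an outline of the construction. We define a finite group $G$, generated by two copies of the additive group of a fixed field, and call their cosets lines. The functions on $G$ that have low degree on every line form a Tanner code, and degrees add when codewords are multiplied. We obtain codewords as the constant terms of power series attached to the points of $G$. In Section \ref{sec:graphs} these series give both the rate of the code and the expansion of the graph of lines.

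The main step, in Section \ref{sec:codes}, is to encode many messages together at constant cost per symbol. Encoding reduces to splitting a series into a horizontal part and a vertical part. Frobenius powers pack many splitting problems into one problem of larger degree. Interpolation along lines solves most of the large problem, and the remainder unpacks into a quarter as many problems as we began with. The total cost is a geometric series.

The encoder commutes with a group of right translations. It therefore also encodes a code on a square complex, which is locally testable and has a certificate of linear size for the sum of the message symbols. In Section \ref{sec:protocol}, one random challenge reduces the satisfiability of $\Phi$ to such sums.

Several ingredients come from earlier work. The square complex is a variant of the left/right Cayley complex of Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} (see also \cite{BE,PK}), and we prove local testability with their correction algorithm. Good locally testable codes with multiplication, with polynomial-time encoders, were constructed in \cite{GJ} and by Li \cite{Li}. Equivariant systematic encoders, and their use to certify that a message vanishes, appear in \cite{GJ}; our sum certificate uses the same principle. Closest to our encoder is the work of Cao \cite{Cao} on network coding. It studies a Reed--Solomon Tanner code on a graph of two families of shears with a Frobenius twist, and bounds its dimension using a covering surface. It also solves related linear systems on packets, at linear cost and up to an error of low rank, by a contracting recursion. Our graph is of the same kind, but we need a solver that is exact and equivariant. Finally, the protocol uses the sumcheck over multiplication codes of Meir \cite{Mei}, and tests an interleaved code by a random linear combination as in \cite{AHIV}.

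\section{Graphs}\label{sec:graphs}

Throughout the paper
\begin{equation}
\ell=2^{24},\qquad q=\ell^2,\qquad \bF=\bF_q .
\end{equation}
These are absolute constants, so an operation in $\bF$ costs $O(1)$ gates. All rings have characteristic two.

\begin{dfn}\label{dfn:group}
Let $\Omega=\bF^{2N}$, with coordinates $\omega_0,\dots,\omega_{2N-1}$. For $\alpha,\beta\in\bF$, let $\sigma_\alpha$ add $\alpha\omega_{i-1}^\ell$ to $\omega_i$ for every odd $i$, and let $\tau_\beta$ add $\beta\omega_{i-1}^\ell$ to $\omega_i$ for every even $i\ge2$. Let $G=G_N\le\bF^2\times\mathrm{Sym}(\Omega)$ be generated by the elements $((\alpha,0),\sigma_\alpha)$ and $((0,\beta),\tau_\beta)$, which we again denote by $\sigma_\alpha$ and $\tau_\beta$. Let $\pi=(\pi_1,\pi_2):G\to\bF^2$ be the projection, and put
\[
K=\ker\pi,\qquad k=|K|=|G|/q^2 .
\]
The sets $\{\sigma_\alpha g:\alpha\in\bF\}$ are the \emph{horizontal lines}, and the sets $\{\tau_\beta g:\beta\in\bF\}$ are the \emph{vertical lines}. The graph $\Gamma$ has the lines as vertices, and each $g\in G$ is an edge joining the two lines through it.
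\end{dfn}

A horizontal line is parametrized by $\pi_1$, and a vertical line by $\pi_2$. The graph $\Gamma$ is simple, connected, bipartite and $q$-regular. Right multiplication by $K$ preserves $\pi$ and is free on both points and lines. The word \emph{equivariant} always refers to this action, which on functions is $(\gamma f)(g)=f(g\gamma)$.

\begin{lem}\label{lem:size}
Given $n$, one can construct in time polynomial in $n$ a group $G$ as above with $\sqrt n\le k=O(\sqrt n)$, together with $O(1)$ generators of $K$. The number $k$ is a power of two.
\end{lem}

\begin{proof}
The generators act on $\Omega$ by unitriangular $\bF_2$-linear maps, so $G$ is a $2$-group. They commute with the shift $t$ by two coordinates, which makes $\Omega$ a free module of rank $96$ over $\bF_2[t]/(t^N)$. Hence the kernel of $G_{N+1}\to G_N$ has bounded order. On vectors with entries in $\bF_2$, the element $\sigma_1\tau_1$ acts by a matrix in $SL_2(\bF_2[t])$ of trace $t$. The trace of its $j$-th power has degree $j$, so $|G_N|\ge N$. Enumerate $G_1,G_2,\dots$ until $k\ge\sqrt n$. The subgroup $K$ has index $q^2$, so it has at most $2q^3$ Schreier generators.
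\end{proof}

We now attach a power series to each point. Let $\Lambda$ be the ring of functions $G\to\bF[[x,y]]$, and let $\fm=x\Lambda+y\Lambda$. Write $\bar f\in\bF^G$ for the reduction of $f$ modulo $\fm$. Define $\xi,\eta\in\Lambda$ by
\begin{equation}
\xi(g)=\pi_1(g)+\sum_{j\ge0}x^{q^j},\qquad \eta(g)=\pi_2(g)+\sum_{j\ge0}y^{q^j},
\end{equation}
so that $\xi^q+\xi=x$ and $\eta^q+\eta=y$. The series $\xi(g)+\pi_1(g)$ is a uniformizer of $\bF[[x]]$. By the Chinese remainder theorem, for every horizontal line $L$ and every $m\ge1$, the map
\begin{equation}\label{eq:crt}
\{p\in\bF[T]:\deg p<qm\}\longrightarrow(\bF[x]/x^m)^L,\qquad p\mapsto\big(p(\xi(g))\big)_{g\in L},
\end{equation}
is a bijection. The analogous statement holds for vertical lines.

\begin{dfn}
For real $a$, let $H_a$ be the space of $f\in\Lambda$ whose restriction to each horizontal line has the form
\[
\sum_{j\ge0}p_j(\xi)\,y^j,\qquad p_j\in\bF[T],\quad\deg p_j\le a+2\ell j .
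\]
The polynomials $p_j$ may depend on the line. Define $V_a$ in the same way, using vertical lines and series $\sum_jp_j(\eta)x^j$. Put $R_a=H_a\cap V_a$.
\end{dfn}

In other words, $H_a$ consists of the series of weight at most $a$, when $\xi$ has weight $1$ and $y$ has weight $-2\ell$. These spaces are $K$-invariant, and
\[
H_aH_b\subset H_{a+b},\qquad \xi\in H_1,\qquad x\in H_q,\qquad \eta,y\in H_0 .
\]
Every statement about $H_a$ has a mirror image for $V_a$, which we use without comment.

Let $P$ be a power of two. At each point, $\xi$ and $\eta$ differ by constants from a pair of formal coordinates. Hence each $f\in\Lambda$ has a unique expansion
\begin{equation}\label{eq:cartier}
f=\sum_{0\le i,j<P}\xi^i\eta^jf_{ij}^P,\qquad f_{ij}\in\Lambda .
\end{equation}
We call the $f_{ij}$ the \emph{$P$-components} of $f$. The maps $f\mapsto f_{ij}$ are the usual Cartier operators. They are additive and equivariant, and they act at each point separately.

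\begin{lem}\label{lem:cartier}
\begin{enumerate}
\item[(i)] If $f\in H_a$, then every $f_{ij}$ lies in $H_{a/P+2\ell}$.
\item[(ii)] If every $f_{ij}$ lies in $H_a$, then $f\in H_{P(a+1)}$.
\item[(iii)] If $f\in\fm^{P(t+1)}$, then every $f_{ij}$ lies in $\fm^t$. If every $f_{ij}$ lies in $\fm^t$, then $f\in\fm^{Pt}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) On a horizontal line, first write $f=\sum_{i,j<P}\xi^iy^jh_{ij}^P$. If $\xi^{i'}y^{j'}$ occurs in $h_{ij}$, then $Pi'\le a+2\ell(Pj'+j)$, so $h_{ij}$ has weight at most $a/P+2\ell$. Now expand each $y^j$ as $\sum_{j'<P}\eta^{j'}r_{jj'}^P$ with $r_{jj'}\in\bF[[y]]$. These coefficients have weight at most $0$.

(ii) This follows from $H_aH_b\subset H_{a+b}$.

(iii) We have $\fm^{P(t+1)}\subset(x^P,y^P)^t\Lambda$, and the components of $h^Pf$ are $hf_{ij}$. The second assertion is immediate.
\end{proof}

Let $\Lambda^K$ be the ring of invariants, and let $\Tr f=\sum_{\gamma\in K}\gamma f$. The next lemma is where the exponent $\ell$ in Definition \ref{dfn:group} matters. The number $B$ in it may grow with $G$.

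\begin{lem}\label{lem:dual}
There are a number $B$, a finite $K$-set $I$, and elements $e_i,e_i^*\in R_B$ for $i\in I$, with $\gamma e_i=e_{\gamma i}$ and $\gamma e_i^*=e^*_{\gamma i}$, such that
\begin{equation}\label{eq:dual}
f=\sum_{i\in I}e_i\Tr(e_i^*f)\qquad\text{for all }f\in\Lambda .
\end{equation}
\end{lem}

\begin{proof}
If a series $u$ has no constant term, the solutions of $z^q+z=u$ are $c+\sum_ju^{q^j}$ with $c\in\bF$. For $\omega\in\Omega$ put $z_0(\omega)=\omega_0$, and for $i\geq 1$ let $z_i(\omega)\in\bF[[x,y]]$ be the solution with constant term $\omega_i$ of
\begin{equation}\label{eq:tower}
z_i^q+z_i=xz_{i-1}^\ell\quad(i\text{ odd}),\qquad z_i^q+z_i=yz_{i-1}^\ell\quad(i\text{ even}).
\end{equation}

We claim that each function $g\mapsto z_i(g\omega)$ lies in $R_1$. Take a horizontal line $\{\sigma_\alpha g\}$ with $\pi_1(g)=0$, and put $\omega'=g\omega$. Define elements of $\bF[T][[y]]$ by $Z_0=\omega_0'$, $\varepsilon_0=0$ and
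\begin{align*}
Z_i&=\omega_i'+(\omega'_{i-1})^\ell\,T+\sum_{j\ge0}\big((T^q+T)\varepsilon_{i-1}^\ell\big)^{q^j}&&(i\text{ odd}),\\
Z_i&=\omega_i'+\varepsilon_i,\qquad\varepsilon_i=\sum_{j\ge0}\big(yZ_{i-1}^\ell\big)^{q^j}&&(i\ge2\text{ even}).
\end{align*}
Give $T$ weight $1$ and $y$ weight $-2\ell$. By induction, $\varepsilon_i$ is divisible by $y$ and has weight at most $-\ell$, and $Z_i$ has weight at most $1$. Indeed, $yZ_{i-1}^\ell$ has weight at most $-2\ell+\ell$, and $(T^q+T)\varepsilon_{i-1}^\ell$ has weight at most $q-\ell^2=0$. Substituting $T=\xi(\sigma_\alpha g)$ gives a solution of \eqref{eq:tower} with constant terms $\sigma_\alpha\omega'$. This proves membership in $H_1$. For $V_1$, exchange the roles of the two parities, keeping $Z_0$ constant.

If $\omega\ne\omega'$ first differ in coordinate $i$, then $z_i(\omega)+z_i(\omega')$ is a nonzero element of $\bF$. Since $K$ acts faithfully on $\Omega$, for $\gamma\in K$ the product
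\[
\prod_{\omega\in\Omega}\prod_i\Big(1+\big(z_i(g\omega)+z_i(g\gamma\omega)\big)^{q-1}\Big)
\]
equals $1$ if $\gamma=1$, and $0$ otherwise. Expand it as $\sum_je_j(g)e_j^*(g\gamma)$, with $e_j,e_j^*$ in the ring $R=\bigcup_aR_a$. This family satisfies \eqref{eq:dual}.

It remains to make the family $K$-stable. The set $J=\Tr R$ is an ideal of $R^K$. By \eqref{eq:dual}, $R$ is a finitely generated $R^K$-module with $JR=R$. By Nakayama's lemma, some element of $1+J$ annihilates $R$, and so it is zero. Thus $\Tr\theta=1$ for some $\theta\in R$. The pairs $\big(\gamma e_j,\gamma(\theta e_j^*)\big)$, indexed by $(j,\gamma)$, are permuted by $K$ and satisfy
\[
\sum_{j,\gamma}(\gamma e_j)\Tr\big(\gamma(\theta e_j^*)f\big)=\sum_\gamma\gamma\big(\theta\cdot\gamma^{-1}f\big)=f .\qedhere
\]
\end{proof}

Taking $P$-components divides weights by $P$. This removes the dependence on $B$.

\begin{pro}\label{pro:split}
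\begin{enumerate}
\item[(i)] Let $m\ge0$ be an integer, and let $a'=a-m(q-2\ell)+2\ell+1$. There is an additive equivariant map $S:\Lambda\to\Lambda$ with $S(\fm^2)\subset\fm$, such that
\[
(xy)^mf\in H_a+V_a\quad\Longrightarrow\quad Sf\in H_{a'}\ \text{ and }\ f+Sf\in V_{a'} .
\]
\item[(ii)] If $h\in H_a\cap(V_a+\fm^2)$, then $\bar h=\bar r$ for some $r\in R_{a+2\ell+1}$.
\end{enumerate}
\end{pro}

\begin{proof}
The ring $\Lambda^K$ consists of the functions $\bF^2\to\bF[[x,y]]$. Each of its elements is uniquely a formal $\bF$-linear combination of the monomials $\xi^i\eta^jx^sy^t$ with $i,j<q$. Give this monomial horizontal weight $i+qs-2\ell t$ and vertical weight $j+qt-2\ell s$.

An invariant element lies in $H_a$ exactly when all its monomials have horizontal weight at most $a$. One direction is clear. For the other, expand each polynomial $p_j(\xi)$ in base $x=\xi^q+\xi$, and write the indicator of each level set of $\pi_2$ as a combination of $1,\eta,\dots,\eta^{q-1}$ over $\bF[[y]]$.

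Choose a power of two $P\ge2B$. Define additive equivariant maps between $\Lambda$ and $(\Lambda^K)^I$ by
\[
\iota(f)=\big(\Tr(e_i^*f^P)\big)_{i\in I},\qquad\rho(c)=\Big(\sum_{i\in I}e_ic_i\Big)_{00},
\]
where the subscript denotes a $P$-component. By \eqref{eq:dual}, $\rho\iota$ is the identity. The map $\iota$ sends $H_a$ to tuples with entries in $H_{Pa+B}$, and $\fm^2$ to tuples with entries in $\fm^{2P}$. By Lemma \ref{lem:cartier}, $\rho$ sends tuples with entries in $H_b$ into $H_{(b+B)/P+2\ell}$, and tuples with entries in $\fm^{2P}$ into $\fm$.

(i) Put $b=P(a-m(q-2\ell))+B$. Define $Sf$ by applying $\iota$, deleting all monomials of horizontal weight greater than $b$, and applying $\rho$. This map is additive and equivariant, and it sends $\fm^2$ into $\fm$. Suppose that $(xy)^mf\in H_a+V_a$. Every monomial of $(xy)^{Pm}\iota(f)=\iota((xy)^mf)$ has one of its two weights at most $Pa+B$. Division by $(xy)^{Pm}$ lowers both weights by $Pm(q-2\ell)$. So the deleted monomials of $\iota(f)$ have vertical weight at most $b$. The claim follows, since $(b+B)/P+2\ell\le a'$.

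(ii) Let $c$ consist of the monomials of $\iota(h)$ with $s+t<2P$. Both weights of each of them are at most $Pa+B$. Hence $r=\rho(c)$ lies in $R_{a+2\ell+1}$, and $h+r\in\fm$.
\end{proof}

Splitting allows us to prescribe values on $K$. For $v\in\bF^K$, define $h_v,h_v':G\to\bF$ by
\[
h_v(\sigma_\alpha\tau_\beta\gamma)=v(\gamma),\qquad h_v'(\tau_\beta\sigma_\alpha\gamma)=v(\gamma)\qquad(\alpha,\beta\in\bF,\ \gamma\in K).
\]
Then $h_v\in H_0$ and $h_v'\in V_0$. They agree at the points where $\pi_1\pi_2=0$, and at all other points $\xi\eta$ is a unit. So there is a unique $w_v\in\Lambda$ with $\xi\eta\,w_v=h_v+h_v'$.

\begin{lem}\label{lem:interp}
We have $w_v\in H_{4\ell}+V_{4\ell}$. If $a\ge0$, $h\in H_a$ and $w_v+h\in V_a$, then $f=h_v+\xi\eta h$ lies in $R_{a+1}$ and $\bar f|_K=v$. In particular $\dim R_{4\ell+1}\ge k$.
\end{lem}

\begin{proof}
We have $xy\,w_v=(\xi^{q-1}+1)(\eta^{q-1}+1)(h_v+h_v')\in H_{q-1}+V_{q-1}$. Proposition \ref{pro:split}(i) with $m=1$ gives the first claim. For the second, note that also $f=h_v'+\xi\eta(w_v+h)$, and that $\bar\xi$ vanishes on $K$.
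\end{proof}

We end the section with the expansion of $\Gamma$. The proof uses an auxiliary function, in the manner of Stepanov's method.

\begin{pro}\label{pro:expansion}
Every nonempty set $\mathcal L$ of fewer than $k/q$ lines contains a line that meets fewer than $8\ell$ other lines of $\mathcal L$.
\end{pro}

\begin{proof}
Suppose not. The lines of $\mathcal L$ cover fewer than $k$ points, so there is a nonzero $f\in R_{4\ell+1}$ such that $\bar f$ vanishes at all of these points. We show that for every $j\ge1$, $f$ is divisible by $y^j$ on each horizontal line of $\mathcal L$, and by $x^j$ on each vertical line of $\mathcal L$.

For $j=1$, the polynomial $p_0$ of the line has $q$ roots and degree at most $4\ell+1$, so it is zero. Assume the claim for $j$. On a horizontal line of $\mathcal L$, the polynomial $p_j$ vanishes to order $j$ at each crossing with a vertical line of $\mathcal L$. It therefore has at least $8\ell j>4\ell+1+2\ell j$ roots, counted with multiplicity, and is zero. Vertical lines are treated in the same way.

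Hence $f(g)=0$ as a series at some point $g$. This forces all the polynomials $p_j$ of both lines through $g$ to vanish. Since $\Gamma$ is connected, $f=0$, a contradiction.
\end{proof}

\section{Codes}\label{sec:codes}

All distances below are relative Hamming distances, and products of words are taken coordinatewise. Every circuit in this section can be constructed in time polynomial in its stated size. Put $d=14\ell$.

\begin{dfn}
The Tanner code $T_e\le\bF^G$ consists of the functions that are polynomials of degree at most $e$ on every line, in the parameter $\pi_1$ or $\pi_2$ of that line.
\end{dfn}

Clearly $T_eT_{e'}\subset T_{e+e'}$, and $\bar f\in T_e$ whenever $f\in R_e$. If a word of $T_{3d}$ is nonzero on a line, then it is nonzero at $q-3d\ge8\ell$ or more of its points. By Proposition \ref{pro:expansion}, it is then nonzero on at least $k/q$ lines. So the distance of $T_{3d}$ is at least
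\begin{equation}
\delta_0=1/(2q^3).
\end{equation}

The main result of this section is the following batch encoder. The codeword that it assigns to one message may depend on the other messages in the batch.

\begin{thm}\label{thm:encoder}
For every $M\ge1$ there is an $\bF$-linear equivariant map $E:(\bF^K)^M\to(T_d)^M$ such that $E(v)_i|_K=v_i$ for all $i$. It is computed by a circuit of size $O(Mk+k^2)$.
\end{thm}

The proof is a recursion on the following objects.

\begin{dfn}
A \emph{splitter of width $M$} is an additive equivariant map $(\Lambda/\fm^4)^M\to(\bF^G)^M$ with the following property. Whenever $f_1,\dots,f_M\in H_{4\ell}+V_{4\ell}$, its output on their residues is $(\bar h_1,\dots,\bar h_M)$, for some $h_i\in H_{13\ell}$ with $f_i+h_i\in V_{13\ell}$.
\end{dfn}

A splitter returns only constant terms. Further terms can be recovered along the lines.

\begin{lem}\label{lem:precision}
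There is an additive equivariant map, computed by $O(k)$ gates, that sends $(f\bmod\fm^4,\ \bar h)$ to $h\bmod\fm^4$ whenever $h\in H_{13\ell}$ and $f+h\in V_{13\ell}$.
\end{lem}

\begin{proof}
Suppose that $h$ is known modulo $\fm^t$, where $1\le t\le3$, and let $i+j=t$. If $i\ge j$, then the polynomial $p_j$ of $h$ on a horizontal line has degree at most $13\ell+2\ell j<qi$. Its residues modulo $x^i$ at the points of the line are known. By \eqref{eq:crt} they determine $p_j$, and hence the coefficient of $x^iy^j$ at each point. If $j>i$, argue in the same way with $f+h$ on vertical lines. Each step applies a fixed linear map of bounded size on every line.
\end{proof}

\begin{lem}\label{lem:base}
There is a splitter of width $1$ with $O(k^2)$ gates.
\end{lem}

\begin{proof}
Put $b=6\ell+1$ and $Y=\{\bar h:h\in H_b\cap(V_b+\fm^2)\}$. We look for an additive equivariant map $S_0:\Lambda/\fm^4\to\bF^G$ such that
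\begin{equation}\label{eq:base}
S_0(h+h')\in\bar h+Y\qquad\text{for all }h\in H_{4\ell},\ h'\in V_{4\ell}.
\end{equation}
Modulo $\fm^4$, all the spaces involved have explicit spanning sets, consisting of monomials supported on single lines. So $Y$ can be computed, and the conditions on $S_0$ form a linear system over $\bF_2$ of size polynomial in $k$.

The system is solvable. Take $S$ from Proposition \ref{pro:split}(i), with $m=0$ and $a=4\ell$. Then $S(h+h')+h\in R_b$, so $S_0f=\overline{Sf}$ is a solution.

Conversely, every solution is a splitter. By Proposition \ref{pro:split}(ii), its output in \eqref{eq:base} is $\overline{h+r}$ with $r\in R_{8\ell+2}$, and we have $h+r\in H_{13\ell}$ and $h'+r\in V_{13\ell}$. Finally, any $\bF_2$-linear map between spaces of dimension $O(k)$ has a circuit of size $O(k^2)$.
\end{proof}

\begin{lem}\label{lem:step}
Let $M$ be a multiple of $q^2/4$. If there is a splitter of width $M$ with $s$ gates, then there is one of width $4M$ with $s+O(Mk)$ gates.
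\end{lem}

\begin{proof}
Put $m=4\ell+1$. By \eqref{eq:crt}, for each $f\in\Lambda$ there is a unique $c^H(f)\equiv f\pmod{x^m}$ that has the form $\sum_jp_j(\xi)y^j$ with $\deg p_j<qm$ on every horizontal line. Thus $c^H(f)\in H_{qm}$. Define $c^V(f)\in V_{qm}$, congruent to $f$ modulo $y^m$, in the same way. The map $c^V$ acts separately on the coefficient of each power of $x$, so it preserves $x^m\Lambda$.

Divide the $4M$ inputs into groups of $q^2$, and index each group as $f_{ij}\in H_{4\ell}+V_{4\ell}$ with $0\le i,j<q$. Treat each group as follows.

\emph{Pack.} Form $f=\sum\xi^i\eta^jf_{ij}^q$. By Lemma \ref{lem:cartier}(ii), $f\in H_{qm}+V_{qm}$.

\emph{Reduce.} Let $h_0=c^H(f)$ and $h_1=c^V(f+h_0)$. Then $f+h_0+h_1$ is divisible by both $x^m$ and $y^m$, so
\begin{equation}\label{eq:reduce}
f=h_0+h_1+(xy)^mf'
\end{equation}
for some $f'\in\Lambda$. Here $(xy)^mf'\in H_{qm}+V_{qm}$. Since $2\ell m+2\ell+1\le9q$, Proposition \ref{pro:split}(i) shows that $f'\in H_{9q}+V_{9q}$.

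\emph{Recurse.} Let $f'_{ij}$ be the $(q/2)$-components of $f'$. There are $q^2/4$ of them. By Lemma \ref{lem:cartier}(i) they lie in $H_{4\ell}+V_{4\ell}$, because $18+2\ell\le4\ell$. All the groups together give $M$ such elements, and we apply the given splitter to them once. Its outputs are the constant terms of elements $h'_{ij}\in H_{13\ell}$ with $f'_{ij}+h'_{ij}\in V_{13\ell}$.

\emph{Unpack.} Put
\[
h'=\sum_{i,j<q/2}\xi^i\eta^j(h'_{ij})^{q/2},\qquad h=h_0+(xy)^mh' .
\]
By \eqref{eq:reduce}, $f+h=h_1+(xy)^m(f'+h')$. So Lemma \ref{lem:cartier}(ii) gives $h\in H_b$ and $f+h\in V_b$, where $b=qm+\frac q2(13\ell+1)$. Let $h_{ij}$ be the $q$-components of $h$. We have
\[
b/q+2\ell=12.5\,\ell+1.5\le13\ell ,
\]
and hence $h_{ij}\in H_{13\ell}$ and $f_{ij}+h_{ij}\in V_{13\ell}$. Output the words $\bar h_{ij}$.

It remains to check that bounded precision suffices. We use Lemma \ref{lem:cartier}(iii). The inputs determine $f$ modulo $\fm^{4q}$. Each of $c^H$ and $c^V$ loses at most $m$ orders of precision, and the division in \eqref{eq:reduce} loses $2m$. Since $4m\le q$, we know $h_0$ and $f'$ modulo $\fm^{3q}$, and therefore $f'_{ij}$ modulo $\fm^4$. This is the input that the splitter needs. Lemma \ref{lem:precision} then gives $h'_{ij}$ modulo $\fm^4$. Hence we know $h$ modulo $\fm^{2q}$, which determines the $\bar h_{ij}$.

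All these maps are additive and equivariant, and they are defined on arbitrary inputs. Apart from the recursive call, they act on a bounded amount of data at each point or on each line. They therefore cost $O(k)$ gates per group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:encoder}]
Start with $q^2/4$ copies of the splitter of Lemma \ref{lem:base}, and apply Lemma \ref{lem:step} until the width is at least $M$. Set the unused inputs to zero. Summing the geometric series, we obtain a splitter of width $M$ and size $O(Mk+k^2)$.

Given $v_1,\dots,v_M$, compute the $w_{v_i}$ modulo $\fm^4$ point by point. Apply the splitter to obtain the $\bar h_i$, and output the words $h_{v_i}+\pi_1\pi_2\bar h_i$. By Lemma \ref{lem:interp}, they lie in $T_{13\ell+1}\subset T_d$ and restrict to $v_i$ on $K$.

This map is equivariant and $\bF_2$-linear. To make it $\bF$-linear, restrict it to messages with entries in $\bF_2$ and extend scalars. This multiplies the size by a constant.
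\end{proof}

We now pass to two dimensions.

\begin{dfn}
Let $\Pi=(G\times G)/K$, where $K$ acts on the right of both coordinates. We regard a word on $\Pi$ as a function with $f(g\gamma,g'\gamma)=f(g,g')$. For a finite-dimensional $\bF$-space $W$, the code $C_e(W)$ consists of the words $f:\Pi\to W$ such that every $f(g,\cdot)$ and every $f(\cdot,g')$ lies in $T_e\otimes W$. Write $C_e=C_e(\bF)$.

We embed $K$ in $\Pi$ by $\gamma\mapsto(\gamma,1)$. The \emph{message} of $f$ is $f|_K$, and $\tot(f)=\sum_{\gamma\in K}f(\gamma,1)$.
\end{dfn}

We have $|\Pi|=q^4k$ and $C_eC_{e'}\subset C_{e+e'}$. The code $C_{3d}$ is a subcode of $T_{3d}\otimes T_{3d}$ with each orbit of coordinates identified. So its distance is at least
\begin{equation}
\delta=\delta_0^2 .
\end{equation}

\begin{lem}\label{lem:extend}
Each of the following can be done by a circuit of size $O(Mk+k^2)$.
\begin{enumerate}
\item[(i)] Let $e\ge d$, and let $\varphi_1,\dots,\varphi_M:G\times K\to\bF$ be $K$-invariant, with every $\varphi_i(\cdot,\gamma)$ in $T_e$. Extend them to codewords $f_i\in C_e$, so that if all the $\varphi_i(g,\cdot)$ vanish for some $g$, then so do all the $f_i(g,\cdot)$.
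\item[(ii)] Given $M$ elements of $\bF^K$, compute codewords of $C_d$ with these messages.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Define $(f_i(g,\cdot))_i=E\big((\varphi_i(g,\cdot))_i\big)$. By equivariance the $f_i$ are words on $\Pi$, so it suffices to compute them for $q^2$ coset representatives $g$. Each $f_i(g,\cdot)$ lies in $T_d$. Each $f_i(\cdot,g')$ is an $\bF$-linear combination of the words $\varphi_j(\cdot,\gamma)$, so it lies in $T_e$.

(ii) Apply (i) to $\varphi_i(g,\gamma)=E(v)_i(g\gamma^{-1})$.
\end{proof}

A \emph{plane} is the image in $\Pi$ of $L\times L'$, where $L$ and $L'$ are lines. There are $4q^2k$ planes, each has $q^2$ points, and each point lies in four of them. The \emph{plane test} for $C_e(W)$ reads a word on a random plane, and accepts if it sees a polynomial of degree at most $e$ in each variable. To analyze it we use the bivariate testing theorem, in the following special case.

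\begin{thm}[Polishchuk and Spielman \cite{PS}]\label{thm:PS}
Let $\bF'$ be a field containing $\bF$, and let $e\le q/10$. Let $w_1,w_2:\bF^2\to\bF'$ be such that the rows of $w_1$ and the columns of $w_2$ have degree at most $e$. If they differ in $D\le q^2/100$ entries, then some polynomial $w$ of degree at most $e$ in each variable differs from each of them in at most $3D$ entries.
\end{thm}

The theorem applies to values in $W$, since $W$ can be identified linearly with an extension field of $\bF$. Two distinct rows of degree at most $e$ differ in at least $0.9q$ entries. Hence for every $D$ there is such a polynomial $w$ with
\begin{equation}\label{eq:agreement}
\#\{\text{rows where }w\ne w_1\}+\#\{\text{columns where }w\ne w_2\}\le200D/q .
\end{equation}
(For $D>q^2/100$, take $w=0$.)

\begin{pro}\label{pro:ltc}
Let $e\le3d$. If the plane test rejects $f:\Pi\to W$ with probability $\epsilon$, then $\dist(f,C_e(W))\le16q^4\epsilon$.
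\end{pro}

\begin{proof}
We may assume that $\epsilon<1/(16q^4)$. Form a graph $X$ on the planes. If $L_1,L_2$ are the lines through $g$, then the image of $\{g\}\times L'$ is an edge joining $L_1\times L'$ to $L_2\times L'$. The images of the sets $L\times\{g'\}$ are edges in the same way. The graph $X$ is simple and $2q$-regular. Since $K$ acts freely on lines, the edges of each of the two kinds form a disjoint union of copies of $\Gamma$.

We run the correction algorithm of \cite{DELLM}. Give each plane a \emph{view}, equal to $f$ if the test accepts there and to $0$ otherwise. Call an edge disputed if the views of its endpoints differ on it. As long as replacing one view by another polynomial of degree at most $e$ in each variable lowers the number of disputed edges, do so. Initially at most $2q\cdot\epsilon\cdot4q^2k$ edges are disputed, and this also bounds the number of steps.

Let $\nu(v)$ be the final number of disputed edges at the plane $v$. The support $U$ of $\nu$ has size at most $16q^3\epsilon k<k/q$. We claim that
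\begin{equation}\label{eq:subeigen}
\frac q{200}\,\nu(v)\le\sum_{v'\sim v}\nu(v') .
\end{equation}
The views of the neighbors of $v$ prescribe a word $w_1$ on the rows of $v$ and a word $w_2$ on its columns. Suppose that these differ in $D$ points. Since the algorithm has stopped, \eqref{eq:agreement} gives $\nu(v)\le200D/q$. At each of the $D$ points, two neighbors of $v$ disagree, so one of them disagrees with the fourth plane through the point. This gives a neighbor of $v$ and a disputed edge at that neighbor, and this pair determines the point. So $D\le\sum_{v'\sim v}\nu(v')$, proving \eqref{eq:subeigen}.

By Proposition \ref{pro:expansion}, in each copy of $\Gamma$ we can delete the vertices of $U$ one at a time, each having fewer than $8\ell$ remaining neighbors in $U$. Hence the edges of $X$ inside $U$ can be oriented with all out-degrees at most $16\ell$. Multiply \eqref{eq:subeigen} by $\nu(v)$ and sum over $v$. Using $2ab\le2^{10}a^2+2^{-10}b^2$, we get
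\[
\frac q{200}\sum_v\nu(v)^2\le\sum_{v\to v'}2\nu(v)\nu(v')\le\big(2^{14}\ell+2^{-9}q\big)\sum_v\nu(v)^2=\frac{3q}{1024}\sum_v\nu(v)^2 .
\]
Therefore $\nu=0$, and the views glue to a codeword. It agrees with $f$ outside the planes that were rejected or changed. So its distance from $f$ is at most $4(1+2q)\epsilon$.
\end{proof}

The last tool is a constant-query certificate for the sum of a message.

\begin{pro}\label{pro:sum}
There are a constant $\epsilon_0>0$ and a \emph{sum test}, which is given $\zeta\in\bF$ and makes $O(1)$ nonadaptive queries to a word $f\in\bF^\Pi$ and to a certificate of length $O(k)$, with the following properties.
\begin{enumerate}
\item[(i)] If $f\in C_{3d}$ and $\tot(f)=\zeta$, then some certificate is accepted with probability $1$. Certificates for $M$ such pairs are computed by a circuit of size $O(Mk+k^2)$.
\item[(ii)] If some certificate is rejected with probability less than $\epsilon_0$, then $f$ is within $\delta/10$ of a codeword of $C_{3d}$ whose sum is $\zeta$.
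\end{enumerate}
\end{pro}

\begin{proof}
Let $\gamma_1,\dots,\gamma_r$ generate $K$, with $r=O(1)$. Fix $f_*\in C_d$ whose message is the indicator of $1$. The certificate consists of words $f_0,\dots,f_r$ on $\Pi$. Define a $K$-invariant function on $G\times K$ by
\[
\varphi(g,\gamma)=f(g,\gamma)+\zeta f_*(g,\gamma)+\sum_{j=1}^r\big(f_j(g,\gamma)+f_j(g,\gamma_j\gamma)\big).
\]
The test applies the plane test for $C_{3d}$ to $f,f_0,\dots,f_r$. It also picks a random $g\in G$ and checks that
\begin{equation}\label{eq:checks}
f_0(1,g)=0,\qquad f_0(g,1)=\varphi(g,1).
\end{equation}
If $m$ and $m_j$ denote the messages of $f$ and $f_j$, then for $\gamma\in K$,
\begin{equation}\label{eq:flow}
\varphi(\gamma,1)=m(\gamma)+\zeta\cdot1_{\gamma=1}+\sum_{j=1}^r\big(m_j(\gamma)+m_j(\gamma\gamma_j^{-1})\big).
\end{equation}

(i) Regard $m_j(\gamma)$ as a value on the edge $\{\gamma,\gamma\gamma_j\}$ of the Cayley graph of $K$. The function $m+\zeta\cdot1_{\gamma=1}$ has total sum zero. So we can make \eqref{eq:flow} vanish everywhere by assigning values to the edges of a fixed spanning tree, starting from the leaves. This takes $O(k)$ additions. Encode the $m_j$ by Lemma \ref{lem:extend}(ii).

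Now $\varphi$ vanishes on $K\times K$, and each $\varphi(\cdot,\gamma)$ lies in $T_{3d}$. This holds for all $M$ pairs. Lemma \ref{lem:extend}(i) therefore extends each $\varphi$ to a codeword $f_0$ with $f_0(1,\cdot)=0$. All the checks pass.

(ii) Let $\epsilon$ be the rejection probability. By Proposition \ref{pro:ltc}, each of the $r+2$ words is within $O(\epsilon)$ of $C_{3d}$. Replace each of them by a nearest codeword. Every query in \eqref{eq:checks} is uniform on a set of density $q^{-2}$ in $\Pi$, so these checks now fail with probability $O(\epsilon)$.

As functions of $g$, both sides of each check now lie in $T_{3d}$. If $\epsilon_0$ is small enough, the checks thus hold for every $g$. Hence $\varphi(\gamma,1)=f_0(\gamma,1)=f_0(1,\gamma^{-1})=0$ for all $\gamma\in K$. Summing \eqref{eq:flow} over $\gamma$ shows that the codeword replacing $f$ has sum $\zeta$.
\end{proof}

\section{Protocol}\label{sec:protocol}

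We can now state and prove the main result in full.

\begin{thm}\label{thm:main}
Fix $\epsilon>0$. Every Boolean circuit $\Phi$ of size $n$ has a two-round public-coin IOP with soundness error $\epsilon$ in which:
\begin{itemize}
\item The prover and the verifier are Boolean circuits of size $O(n)$, constructible from $\Phi$ in deterministic polynomial time.
\item The verifier uses $O(\log n)$ random bits and makes $O(1)$ nonadaptive bit queries.
\end{itemize}
\end{thm}

Introduce a variable over $\bF$ for each gate. Each of the following conditions says that a product of two linear forms equals an affine form: a variable is Boolean, a gate is computed correctly, a public input has its given value, and the output is $1$. By Lemma \ref{lem:size}, after padding we may index both the variables and the conditions by $K\times K$, with $k^2=O(n)$. Thus $\Phi(\sx,\cdot)$ is satisfiable if and only if there are $w_1,w_2,w_3\in\bF^{K\times K}$ with
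\begin{equation}\label{eq:system}
w_1=A_1w_3,\qquad w_2=A_2w_3,\qquad w_1w_2=A_3w_3+c .
\end{equation}
The matrices $A_i$ have $O(n)$ nonzero entries, and only $c$ depends on $\sx$. A solution is computed from a witness by $O(n)$ gates.

For $g\in G$, let $\chi_g\in\bF^K$ represent the functional $v\mapsto E(v)(g)$, where $E$ is the encoder for $M=1$. If $v\ne0$, then $\langle\chi_g,v\rangle\ne0$ for at least a $\delta_0$ fraction of the $g$. A \emph{challenge} is a uniform triple $(\lambda,g_1,g_2)\in\bF^3\times G\times G$. It determines
\begin{gather*}
r=\chi_{g_1}\otimes\chi_{g_2},\qquad r_0=\lambda_3r,\qquad r_1=\lambda_1r,\qquad r_2=\lambda_2r,\\
r_3=(\lambda_1A_1+\lambda_2A_2+\lambda_3A_3)^{\mathsf T}r,\qquad\zeta=\lambda_3\langle r,c\rangle .
\end{gather*}
Combining the three equations in \eqref{eq:system} with coefficients $\lambda_i$, and pairing with $r$, gives
\begin{equation}\label{eq:hashed}
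\sum_{K\times K}\big(r_0w_1w_2+r_1w_1+r_2w_2+r_3w_3\big)=\zeta .
\end{equation}
If a fixed triple $(w_1,w_2,w_3)$ violates \eqref{eq:system}, then it violates \eqref{eq:hashed} with probability at least $(1-1/q)\delta_0^2\ge\delta/2$.

For $z\in\bF^{K\times K}$, define $\hat z\in\bF^{\Pi\times\Pi}$ by two applications of Lemma \ref{lem:extend}(ii). First encode the $k$ columns of $z$, and then encode the $|\Pi|$ rows of the result. This costs $O(k^2)$ gates, and
\begin{equation}\label{eq:hat}
\hat z|_{K\times K}=z,\qquad\hat z(p,\cdot)\in C_d\ \ (p\in\Pi),\qquad\hat z(\cdot,\gamma)\in C_d\ \ (\gamma\in K).
\end{equation}
The other columns need not be codewords. Also let $\hat\chi\in C_d$ be the encoding of $\chi_{g_1}$.

\begin{prot}\label{prot}
\leavevmode
\begin{description}
\item[First round.] The prover sends $y_i=\hat w_i\in\bF^{\Pi\times\Pi}$ for $i=1,2,3$.

\item[Challenge.] The verifier sends $(\lambda,g_1,g_2)$. For each $p\in\Pi$ this defines the words
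\[
u_p=\big(\hat r_0y_1y_2+\hat r_1y_1+\hat r_2y_2+\hat r_3y_3\big)(p,\cdot),\qquad v_p=\hat\chi\cdot\sum_{i=1}^3\lambda_iy_i(p,\cdot).
\]
The verifier computes $\hat r_j$ and $\hat\chi$ itself, so it can read a symbol of $u_p$ or $v_p$ by reading three symbols of the first round.

\item[Second round.] The prover sends words $s,t\in\bF^\Pi$, given by $s(p)=\tot(u_p)$ and $t(p)=\tot(v_p)$. It also sends sum certificates for the pair $(s,\zeta)$, and for all the pairs $(u_p,s(p))$ and $(v_p,t(p))$.

\item[Decision.] The verifier picks a random $p\in\Pi$. It runs the plane test for $C_d$ on $t$ and on the three words $y_i(p,\cdot)$. It runs the sum test on $(u_p,s(p))$, $(v_p,t(p))$ and $(s,\zeta)$. It accepts if all these tests accept.
\end{description}
\end{prot}

\begin{pro}\label{pro:complete}
If the $w_i$ satisfy \eqref{eq:system}, then the verifier always accepts. Both parties have circuits of size $O(n)$.
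\end{pro}

\begin{proof}
By \eqref{eq:hat}, the rows $y_i(p,\cdot)$ lie in $C_d$, and $u_p,v_p\in C_{3d}$. As a function of $p$, the word $s$ is a sum of products of at most three columns indexed by $K$. Hence $s\in C_{3d}$. Likewise $t$ is a linear combination of such columns, so $t\in C_d$. By \eqref{eq:hashed}, $\tot(s)=\zeta$. So all the certificates exist, and all the tests pass.

Given $g$, the vector $\chi_g$ is read from a table by $O(k^2)$ gates. The $r_j$ and $\zeta$ then cost $O(n)$ gates, since the $A_i$ are sparse and fixed. The encodings and the words $u_p,v_p,s,t$ cost $O(k^2)$ gates. So do the $2|\Pi|+1$ certificates, by Proposition \ref{pro:sum}(i). The verifier computes the same $\hat r_j$, $\hat\chi$ and $\zeta$, selects $O(1)$ of their entries, and finds its query positions from tables with $O(k)$ rows.
\end{proof}

\begin{pro}\label{pro:sound}
There is an absolute constant $\epsilon_2>0$ such that, if \eqref{eq:system} has no solution, every prover is rejected with probability at least $\epsilon_2$.
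\end{pro}

\begin{proof}
We may assume that the prover is deterministic, so that $y_1,y_2,y_3$ are fixed. Let $Z_i(p)\in\bF^K$ be the message of a codeword of $C_d$ nearest to $y_i(p,\cdot)$. This defines a word $Z:\Pi\to W$, where $W=(\bF^K)^3$, which does not depend on the challenge. For any $Y:\Pi\to W$ and any challenge, put
\begin{align*}
s_Y(p)&=\sum_{\gamma\in K}\Big(\hat r_0(p,\gamma)Y_1(p)_\gamma Y_2(p)_\gamma+\sum_{i=1}^3\hat r_i(p,\gamma)Y_i(p)_\gamma\Big),\\
t_Y(p)&=\Big\langle\chi_{g_1},\sum_{i=1}^3\lambda_iY_i(p)\Big\rangle .
\end{align*}
Let $\mu$ be the rejection probability conditioned on the challenge. We must bound $\mathbb E\mu$ from below.

Fix the challenge, and put $\epsilon_1=\min\{\epsilon_0,\delta/(160q^4)\}$. Call $p$ good if the rejection probability conditioned also on $p$ is less than $\epsilon_1$. At most a $\mu/\epsilon_1$ fraction of the $p$ are not good.

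Let $p$ be good. By Proposition \ref{pro:ltc}, each $y_i(p,\cdot)$ is within $\delta/10$ of $C_d$. So $u_p$ is within $3\delta/10$ of a codeword of $C_{3d}$ with sum $s_Z(p)$. By Proposition \ref{pro:sum}(ii), it is also within $\delta/10$ of a codeword with sum $s(p)$. The two codewords must coincide, so $s(p)=s_Z(p)$. In the same way $t(p)=t_Z(p)$. Thus
\begin{equation}\label{eq:close}
\dist(s,s_Z)\le\mu/\epsilon_1,\qquad\dist(t,t_Z)\le\mu/\epsilon_1 .
\end{equation}

Suppose first that $\dist(Z,C_d(W))>\delta/10$. By Proposition \ref{pro:ltc}, $Z$ fails the plane test on at least a $\delta/(160q^4)$ fraction of the planes. On each such plane, some linear check of the local code takes a nonzero value in $W$. With probability at least $\delta_0/2$ over the challenge, the same check is violated by $t_Z$. On the other hand, by \eqref{eq:close}, $t_Z$ fails on at most a $\mu+q^2\mu/\epsilon_1$ fraction of the planes. Therefore
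\[
(1+q^2/\epsilon_1)\,\mathbb E\mu\ge\frac{\delta\delta_0}{320q^4}.
\]

Suppose now that $Z$ is within $\delta/10$ of some $Y\in C_d(W)$, and fix such a $Y$. Its message is a triple of elements of $\bF^{K\times K}$, which violates \eqref{eq:system}. By \eqref{eq:hat}, $s_Y$ lies in $C_{3d}$, and $\tot(s_Y)$ is the left side of \eqref{eq:hashed} for this triple. So $\tot(s_Y)\ne\zeta$ with probability at least $\delta/2$.

For each such challenge we claim that $\mu\ge\epsilon_1\delta/10$. Otherwise, since $\dist(s_Z,s_Y)\le\delta/10$, \eqref{eq:close} gives $\dist(s,s_Y)\le\delta/5$. Also $\mu<\epsilon_0$, so $s$ is within $\delta/10$ of a codeword of $C_{3d}$ with sum $\zeta$. That codeword must be $s_Y$, a contradiction. Hence $\mathbb E\mu\ge\epsilon_1\delta^2/20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Run $j=\lceil\epsilon_2^{-1}\ln(1/\epsilon)\rceil$ copies of Protocol \ref{prot} in parallel, with independent coins, and accept if all of them accept. Suppose that \eqref{eq:system} has no solution, and fix the first round. For given challenges, the final tests of the copies are independent and read disjoint strings. So the best acceptance probability is the product of the best acceptance probabilities of the copies. Averaging over the independent challenges and using Proposition \ref{pro:sound}, we get at most $(1-\epsilon_2)^j\le\epsilon$.

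Completeness and the bounds on size follow from Proposition \ref{pro:complete}. The verifier reads $O(1)$ symbols of $\bF$. It makes $O(1)$ uniform choices from sets whose sizes are powers of two and at most $O(k)$, so it uses $O(\log n)$ random bits.
\end{proof}

\begin{rem}
The public input enters the verifier's work only through $\zeta$, which is an affine function of $\sx$. If the verifier tosses its coins in advance and keeps them private until they are needed, it can do all the work that depends on $\Phi$ before seeing $\sx$. It then needs time $O(|\sx|+\log n)$ for one execution.
\end{rem}

\section{Linear-size provers: further questions}\label{sec:problems}

Our soundness error is constant, as in \cite{RR}. Repetition gives error $2^{-\lambda}$ with a prover of size $O(\lambda n)$. The final tests can be repeated at no cost to the prover, so the expense comes from the challenge, which checks the wiring by a single equation over $\bF$. We do not know whether every circuit has a constant-round IOP with a linear-size prover, few queries and negligible error.

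The challenge is also the only use of interaction. Removing it would give PCPs of linear length, and our argument does not suggest how to do this.

Finally, the constants above are enormous, and we have not tried to reduce them. The large value of $\ell$ is needed for Proposition \ref{pro:ltc}; the recursion in Lemma \ref{lem:step} works already for $\ell\ge32$. It would be interesting to find a version of the encoder that is efficient in practice.

\end{document}
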